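\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\def\CC{\mathbb C}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\def\TT{\mathcal T}
\def\LL{\mathcal L}
\def\exc{\le_{\rm exc}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Exceptional sets in Vojta's abc conjecture]{Exceptional sets in Vojta's abc conjecture\\ for entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vojta's general abc conjecture for entire curves has two forms. One concerns Zariski dense curves, and the other concerns all curves outside a fixed proper algebraic subset. We prove that the first implies the second, with an effective bound for the degree of the exceptional set. As an application we obtain the second form unconditionally, on every projective log pair of any dimension, for two classes of curves: those whose Zariski closure has dimension at most two, and those whose coordinates are rational in an arbitrary number of units. In particular, on a threefold it holds for all algebraically degenerate curves. The conjecture for general Zariski dense curves in dimension at least three is not proved here.
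\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
This article is about the exceptional set in the complex version of Vojta's general abc conjecture, which we state first. A \emph{log pair} $(X,D)$ is a smooth complex projective variety together with a reduced simple normal crossings divisor, possibly empty. An \emph{entire curve} is a non-constant holomorphic map from $\CC$. The symbol $\exc$ denotes an inequality that holds for all $r\ge1$ outside a set of finite Lebesgue measure.

\begin{conjecture}[{\cite{Vojta}, \cite[Conjecture 3]{GNSW}}]\label{conj}
Let $(X,D)$ be a log pair and $A$ an ample divisor on $X$.
\begin{enumerate}
\item[{\rm(a)}] Every Zariski dense entire curve $f:\CC\to X$ satisfies
\[
T_{K_X+D,f}(r)\exc N^{(1)}_f(D,r)+o(T_{A,f}(r)).
\]
\item[{\rm(b)}] For each $\epsilon>0$ there is a proper Zariski closed subset $Z\subset X$ such that every entire curve $f$ not contained in $Z$ satisfies
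\begin{equation}\label{abc}
T_{K_X+D,f}(r)\exc N^{(1)}_f(D,r)+\epsilon T_{A,f}(r).
\end{equation}
\end{enumerate}
\end{conjecture}

Part (b) implies part (a), but the converse is not formal. If (a) is applied to the Zariski closure $V$ of a degenerate curve, it yields the canonical class of $V$ instead of that of $X$. The difference involves the normal sheaf of $V$, and $V$ ranges over subvarieties of unbounded degree.

Let $f$ be an entire curve with Zariski closure $V$. A \emph{quotient} of $f$ is a curve $\psi\circ f:\CC\to B$, where $\psi:V\dashrightarrow B$ is a dominant rational map to a smooth projective variety of positive dimension. Quotients are Zariski dense, and $\dim B\le\dim V$. Our main result is as follows.

\begin{theorem}\label{main}
Let $(X,D)$ be a log pair, $A$ an ample divisor on $X$, and $\epsilon>0$. There is a proper Zariski closed subset $Z\subset X$, depending only on these data, with the following property. Let $f:\CC\to X$ be an entire curve not contained in $Z$. If each quotient of $f$ satisfies Conjecture \ref{conj}(a) for every simple normal crossings divisor on its target, then \eqref{abc} holds.

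In particular, Conjecture \ref{conj}(a) in dimensions at most $n$ implies Conjecture \ref{conj}(b) in dimension $n$.
\end{theorem}

\begin{remark*}
The set $Z$ is constructed unconditionally. It lies in a hypersurface whose degree is bounded in terms of $\epsilon$ and of intersection numbers on a resolution described in Section \ref{sec:main}.
\end{remark*}

Write $\CC(f)$ for the field of meromorphic functions generated by the affine coordinates of $f$. A \emph{unit} is an entire function without zeros. The next theorem has no conjectural hypothesis.

\begin{theorem}\label{uncond}
With $Z$ as in Theorem \ref{main}, the inequality \eqref{abc} holds for every entire curve $f$ not contained in $Z$ such that either
\begin{enumerate}
\item[{\rm(i)}] $\CC(f)$ has transcendence degree at most two, or
\item[{\rm(ii)}] $\CC(f)\subset\CC(u_1,\dots,u_k)$ for some $k$ and some units $u_1,\dots,u_k$.
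\end{enumerate}
\end{theorem}

\begin{remark*}
In (ii) the set $Z$ is independent of $k$ and of the rational functions that express $f$ in the units. For example, one set serves for all curves whose coordinates are exponential polynomials. By (i), parts (a) and (b) of the conjecture are equivalent on any given log pair of dimension three.
\end{remark*}

We record two special cases. The first is Cartan's second main theorem with truncation at level one. The second is a complex form of the Lang--Vojta conjecture.

\begin{corollary}\label{cor}
In both statements, $f$ ranges over the entire curves satisfying {\rm(i)} or {\rm(ii)}.
\begin{enumerate}
\item[{\rm(1)}] Let $H_1,\dots,H_q\subset\PP^n$ be hyperplanes in general position and let $\epsilon>0$. Every $f$ not contained in a fixed hypersurface satisfies
\[
(q-n-1-\epsilon)T_f(r)\exc\sum_{i=1}^qN_f^{(1)}(H_i,r).
\]
\item[{\rm(2)}] If $K_X+D$ is big, there is $c>0$ such that every $f$ not contained in a fixed proper closed subset satisfies $T_{A,f}(r)\exc cN^{(1)}_f(D,r)$.
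\end{enumerate}
\end{corollary}

These results rest on a height inequality over function fields. In it, the Euler characteristic of the base curve is replaced by a slope on any variety through which the point factors. A morphism of log pairs $g:(V,\Delta)\to(X,D)$ is a morphism with $g^{-1}(D)\subset\Delta$. For a vector bundle on a curve, $\mu^+_{\max}$ denotes the maximum of $0$ and the slopes of its nonzero subsheaves.

\begin{theorem}\label{tech}
Let $(X,D)$ be a log pair, $A$ an ample divisor on $X$, and $\epsilon>0$. There are a constant $c$ and a proper Zariski closed subset $Z\subset X$ such that
\begin{equation}\label{techineq}
\deg(g\gamma)^*(K_X+D)\le c\,\mu^+_{\max}\big(\gamma^*\Omega^1_V(\log\Delta)\big)+\epsilon\deg(g\gamma)^*A
\end{equation}
for every morphism of log pairs $g:(V,\Delta)\to(X,D)$ and every morphism $\gamma:C\to V$ from a smooth projective curve with $\gamma(C)\not\subset\Delta\cup g^{-1}(Z)$. Both $c$ and the degree of a hypersurface containing $Z$ can be bounded effectively.
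\end{theorem}

\begin{remark*}
For $(V,\Delta)=(C,S)$ the slope is $2g(C)-2+|S|$. We claim no novelty in that case, which is a geometric inequality of the kind proved by OpenAI \cite[\S14]{OAI}. For Theorem \ref{main} we need $V$ of arbitrary dimension and curves $C$ whose genus is not controlled.
\end{remark*}

We now describe earlier work. In dimension one, Conjecture \ref{conj} is Nevanlinna's second main theorem. Noguchi, Winkelmann and Yamanoi \cite{NWY} obtained truncation at level one for Zariski dense curves in semi-abelian varieties. Guo, Nguyen, Sun and Wang \cite{GNSW}, building on Corvaja and Zannier \cite{CZ}, constructed effective exceptional sets for algebraic tori over function fields and explained how to do the same for entire curves in tori.

In December 2026, proofs of Vojta's conjecture over number fields were announced by Alp\"oge and a collaborator and by OpenAI \cite{OAI}; see \cite[\S1]{GHX1}. Guo, Hou and Xie then proved the Green--Griffiths--Lang conjecture for surfaces \cite{GHX1} and both parts of Conjecture \ref{conj} for surfaces \cite{GHX2}. Theorem \ref{uncond}(i) removes the restriction on the ambient dimension from \cite[Theorem 1.2]{GHX2}. Theorem \ref{uncond}(ii) extends the complex abc inequality of \cite{GNSW} from toric varieties to all log pairs. Our argument uses the Zariski dense theorems of \cite{NWY} and \cite{GHX2} as inputs.

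The strategy for Theorem \ref{tech} is that of \cite{OAI}, as reported in \cite[\S1]{GHX1} and \cite[\S1.4]{GHX2}. One replaces ordinary jets by jets over Witt vectors and concludes that a bad curve lies in a hypersurface of bounded degree. No statement of \cite{OAI} is used, and we prove what we need. Witt jets were used in Diophantine geometry by Raynaud \cite{Ray} and Buium \cite{Bui}. The averaging that produces the canonical class is due to Demailly \cite{Dem}, and in algebraic form to Cadorel \cite{Cad}. Our zero estimate follows Faltings' product theorem \cite{Fal}.

To pass to entire curves, we add one auxiliary coordinate that absorbs the truncated counting function. This is in the spirit of Vojta \cite{Vojta00}. Part (a) and the theorem of Campana and P\u aun \cite{CP} then show that a logarithmic tangent bundle has nonnegative slopes along the class of the entire curve. Finally, we approximate that class by algebraic curves on which the slopes are almost nonnegative.

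Section \ref{sec:prelim} reviews characteristic functions and slopes, and sets up logarithmic Witt jets. Section \ref{sec:lemmas} contains a lifting lemma and the zero estimate. Theorem \ref{tech} is proved in Section \ref{sec:tech}, Theorem \ref{main} in Section \ref{sec:main}, and the applications in Section \ref{sec:appl}. Section \ref{sec:remarks} explains where the method stops.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and characteristic functions}
We write $T_{E,f}$, $m_f(E,r)$ and $N_f(E,r)$ for the characteristic, proximity and counting functions of a divisor $E$, always for $r\ge1$; see \cite{Vojta}. In $N^{(1)}_f(E,r)$ each point of $f^{-1}(E)$ is counted once. If $E$ is effective and does not contain $f$, the first main theorem says that
\[
T_{E,f}(r)=m_f(E,r)+N_f(E,r)+O(1),
\]
and both terms on the right are bounded below. Line bundles are written additively when convenient.

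\subsection{Movable classes and slopes}
Let $V$ be a smooth complex projective variety. A class $\beta\in N_1(V)_{\mathbb R}$ is \emph{movable} if it is nonnegative on every effective divisor. Such a class defines slopes and Harder--Narasimhan filtrations of torsion free sheaves. We use three known facts.
\begin{enumerate}
\item[(M1)] The extreme slopes $\mu_{\max,\beta}$ and $\mu_{\min,\beta}$ are additive on tensor products modulo torsion \cite{GKP}.
\item[(M2)] A foliation $\mathcal F\subset T_V$ with $\mu_{\min,\beta}(\mathcal F)>0$ is generically the relative tangent sheaf of a dominant rational map \cite[Theorem 1.1]{CP}.
\item[(M3)] Every class in the interior of the movable cone is a positive product $\langle L^{\dim V-1}\rangle$ of a big divisor class \cite{LX}. Hence it is a limit of push-forwards of complete intersection classes from birational models. Thus, for any proper closed $S\subset V$, every movable class is a limit of positive multiples of classes of irreducible curves not contained in $S$.
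\end{enumerate}

\begin{lemma}\label{approx}
Let $\TT$ be a vector bundle of rank $e\ge2$ on $V$, let $\beta$ be a movable class with $\mu_{\min,\beta}(\TT)\ge0$, and let $S\subset V$ be a proper closed subset. There are morphisms $\gamma_k:C_k\to V$ from smooth projective curves, with images not contained in $S$, and numbers $\lambda_k>0$ such that
\[
\lambda_k\gamma_{k*}[C_k]\to\beta\quad\text{and}\quad\lambda_k\,\mu^+_{\max}(\gamma_k^*\TT^\vee)\to0.
\]
\end{lemma}
\begin{proof}
Let $P\to V$ parametrize $e$-tuples of lines in the fibers of $\TT$, and let $\mathcal S_1,\dots,\mathcal S_e$ be the tautological line bundles. Extend $\beta$ to a linear form $\tilde\beta$ on $N^1(P)_{\mathbb R}=N^1(V)_{\mathbb R}\oplus\bigoplus\mathbb R\mathcal S_i$ by putting $\mathcal S_i\cdot\tilde\beta=0$. An effective divisor of class $M-\sum m_i\mathcal S_i$ gives a nonzero map $M^\vee\to\bigotimes\Sym^{m_i}\TT^\vee$. By (M1) this forces $M\cdot\beta\ge0$, so $\tilde\beta$ is movable.

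Apply (M3) on $P$, taking as closed subset the union of the preimage of $S$ and the locus where the lines are dependent. On the normalization $C_k$ of an approximating curve, $\gamma_k^*\TT^\vee$ injects into $\bigoplus\mathcal S_i^\vee$. Its maximal slope is therefore at most $\max_i(-\deg\mathcal S_i|_{C_k})$, and $\lambda_k\deg\mathcal S_i|_{C_k}\to0$.
\end{proof}

\subsection{Polynomials associated with Witt vectors}\label{ss:witt}
Fix a prime $p$ and an integer $N\ge1$, and put $\mathbf k=\overline{\mathbb F}_p$. For a $\mathbf k$-algebra $R$, let $W(R)$ be the ring of Witt vectors $a=(a_0,\dots,a_N)$. Write $[\,\cdot\,]$ for the Teichm\"uller map and $\mathsf V$ for the shift. Then
\begin{equation}\label{wittrule}
a=\sum_j\mathsf V^j[a_j],\qquad\mathsf V^i[b]\cdot\mathsf V^j[b']=\mathsf V^{i+j}[b^{p^j}b'^{p^i}].
\end{equation}
Give $a_j$ the \emph{weight} $p^j$. The $j$-th component of a sum is homogeneous of weight $p^j$. The $j$-th component of a product is homogeneous of weight $p^j$ in each factor.

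A \emph{degree function} on $R$ is a map $\deg:R\to\mathbb R\cup\{-\infty\}$ that is at most $0$ on $\mathbf k$ and satisfies $\deg(bb')\le\deg b+\deg b'$ and $\deg(b+b')\le\max(\deg b,\deg b')$. For $\theta\ge0$ put
\[
W^\theta(R)=\{a\in W(R):\deg a_j\le jp^j\theta\text{ for all }j\}.
\]
This set is closed under addition by homogeneity, and then under multiplication by \eqref{wittrule}. So it is a $W(\mathbf k)$-subalgebra. It contains the inverse of each of its elements with $a_0=1$, because $1-a$ is then nilpotent.

Let $X$ be smooth of relative dimension $n$ over the full Witt ring of $\mathbf k$, and let $D$ be a relative simple normal crossings divisor. A bar denotes reduction modulo $p$. A \emph{chart} is an affine open set $U$ with an \'etale map $(x_1,\dots,x_n):U\to\mathbb A^n$ such that $D\cap U=\{x_1\cdots x_n=0\}$. Some of the $x_i$ may be units. Put
\[
R_U=\OO(\bar U)[\xi_{ij}:1\le i\le n,\ 1\le j\le N],\qquad\deg\xi_{ij}=jp^j,
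\]
with coefficients of degree $0$. The surjection $W^1(R_U)\to\OO(\bar U)$ has nilpotent kernel. By \'etaleness, reduction modulo $p$ therefore lifts to a unique algebra homomorphism
\[
\iota:\OO(U)\to W^1(R_U)\quad\text{with}\quad\iota(x_i)=[\bar x_i]\,(1,\xi_{i1},\dots,\xi_{iN}).
\]
Away from $D$, the scheme $\operatorname{Spec}R_U$ represents the functor $R\mapsto(U\setminus D)(W(R))$. In the next lemma, $\partial_i=\partial/\partial x_i$, and ``lower terms'' involve only the $\xi_{i'j'}$ with $j'<j$.

\begin{lemma}\label{jets}
Let $h,b\in\OO(U)$ with $\bar b\ne0$, and let $1\le j\le N$.
\begin{enumerate}
\item[{\rm(i)}] The component $\iota(h)_j$ has degree at most $jp^j$. It equals $\sum_i\overline{(x_i\partial_ih)}^{\,p^j}\xi_{ij}$ plus lower terms.
\item[{\rm(ii)}] If $h$ is a unit times a monomial in the $x_i$, then $\iota(h)=[\bar h](1,\xi_1(h),\dots,\xi_N(h))$. Here $\xi_j(h)\in R_U$ has degree at most $jp^j$ and equals $\sum_i\overline{(x_i\partial_ih/h)}^{\,p^j}\xi_{ij}$ plus lower terms.
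\item[{\rm(iii)}] Statement {\rm(i)} holds for $h/b$ in $R_U[1/\bar b]$, and $\bar b^{\,(j+1)p^j}\iota(h/b)_j\in R_U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Work modulo $\mathsf V^{j+1}$. The variable $\xi_{ij}$ contributes $\mathsf V^j[\bar x_i^{p^j}\xi_{ij}]$ to $\iota(x_i)$. This term lies in an ideal of square zero, on which a Witt vector $a$ acts through $a_0^{p^j}$. Taylor's formula gives (i).

Statement (ii) holds for units by (i), and for the $x_i$ by definition. It is stable under products.

The first part of (iii) is (i) for the chart $U[1/b]$. For the second, use the degree function $r\mapsto\min\{e\ge0:\bar b^er\in R_U\}$. Both $\iota(h)$ and $\iota(b)/[\bar b]$ lie in the corresponding ring $W^1$. Hence so does $[\bar b]\,\iota(h/b)$.
\end{proof}

By (ii), the rings $R_U$ glue to a sheaf of algebras on $\bar X$, and the polynomials of degree at most $M$ form a vector bundle $\mathcal E_M$. Order the monomials lexicographically by their total degrees $(m_N,\dots,m_1)$ in the variables of each level, counting each variable once. This filters $\mathcal E_M$ with quotients
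\begin{equation}\label{graded}
\bigotimes_{j=1}^N\Sym^{m_j}\big(\mathrm{Fr}^{j*}\Omega^1_{\bar X}(\log\bar D)\big),\qquad\sum_jjp^jm_j\le M,
\end{equation}
where $\mathrm{Fr}$ is the absolute Frobenius.

\section{Some lemmas in characteristic $p$}\label{sec:lemmas}
Let $C$ be a smooth projective curve over $\mathbf k$ with function field $K$, and let $\Theta=\sum\theta_v\,v$ be an effective divisor on $C$. We also write $v$ for the order function at the point $v$. Let $(X,D)$ be as in Section \ref{ss:witt}, and let $\phi:C\to\bar X$ have image not contained in $\bar D$. A point $Q\in(X\setminus D)(W(K))$ is a \emph{$\Theta$-bounded lift} of $\phi$ if it reduces to $\phi$ and
\[
v(\xi_{ij}(Q))\ge-jp^j\theta_v
\]
for all $v,i,j$, in a chart around $\phi(v)$. By Lemma \ref{jets}(ii), this does not depend on the chart. The same lemma shows that morphisms of pairs send $\Theta$-bounded lifts to $\Theta$-bounded lifts, since coordinates pull back locally to units times monomials.

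\begin{lemma}\label{lift}
Suppose that $E(\Theta)$ is ample, where $E=\phi^*T_{\bar X}(-\log\bar D)$. After replacing $C$ by a finite purely inseparable cover and $\Theta$ by its pull-back, $\phi$ has a $\Theta$-bounded lift.
\end{lemma}
\begin{proof}
Suppose that the coordinates of level less than $j$ have been chosen. By Lemma \ref{jets}(ii), the local choices of $(\xi_{1j},\dots,\xi_{nj})$ with poles bounded by $jp^j\Theta$ form a torsor under $\mathrm{Fr}^{j*}(E(j\Theta))$. Since $E(j\Theta)$ is ample, so is $\mathrm{Fr}^{e*}(E(j\Theta))\otimes K_C^{-1}$ for large $e$. By Serre duality, $H^1(C,\mathrm{Fr}^{e*}(E(j\Theta)))$ then vanishes. So the torsor acquires a section on a Frobenius cover, and we proceed to level $j+1$.
\end{proof}

Now let $G=W^n$ be the additive group of $n$-tuples of Witt vectors. Its coordinates $t_{lj}$, with $1\le l\le n$ and $0\le j\le N$, have weight $p^j$. The \emph{index} of a nonzero polynomial $\Psi\in\mathbf k[G]$ at a point $a$ is the least weight of a monomial in $\tau$ that occurs in $\Psi(a+\tau)$. The sum here is Witt addition.

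\begin{lemma}\label{zero}
Let $\rho\ge1$, and put $s=n(N+1)$ and $\delta=s\,(2\rho(s+1))^s$. Suppose that $p>\delta$. Let $d>0$, and let $\Psi\ne0$ have all its monomials of weight at most $d$. Then the points where $\Psi$ has index at least $d/\rho$ are mapped by $(t_{10},\dots,t_{n0})$ into a hypersurface of $\mathbb A^n_{\mathbf k}$ of degree at most $\delta$.
\end{lemma}
\begin{proof}
Write $\Psi(t+\tau)=\sum\Psi_\nu(t)\tau^\nu$, and let $|\nu|$ be the weight of $\tau^\nu$. Since addition is homogeneous, each $\Psi_\nu$ has weight at most $d$, and its index at any point is at least that of $\Psi$ minus $|\nu|$.

Put $\vartheta=d/(\rho(s+1))$. For $1\le i\le s+1$, let $Z_i\subsetneq G$ be the locus where $\Psi$ has index at least $i\vartheta$. It is cut out by the $\Psi_\nu$ with $|\nu|<i\vartheta$. Through a point of $Z_{s+1}$ choose nested components of $Z_1,\dots,Z_{s+1}$. Their dimensions lie in $[0,s-1]$, so two consecutive ones coincide. Thus $Z_{s+1}$ is covered by varieties $Y$, each of which is a component of some $Z_i$ with $i\le s$ and is contained in $Z_{i+1}$.

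Fix $i$ and the codimension $c$ of $Y$. Let $g_1,\dots,g_c$ be general linear combinations of the equations of $Z_i$. Each such $Y$ is a component of $\{g_1=\dots=g_c=0\}$, of some multiplicity $\ell(Y)$. Every $g_l$ has index at least $\vartheta$ along $Y$.

Grade the Lie algebra $\mathfrak g=\bigoplus\mathfrak g_j$ by level. Let $T\subset\mathfrak g$ be the tangent space of $Y$ at a general point $y$, translated to the origin. Put $e_j=\dim(T\cap\mathfrak g_{\le j})$. Let $d_j$ be the dimension of the closure $Y_j$ of the projection of $Y$ to the levels $0,\dots,j$. That projection is a homomorphism, so $e_j\le d_j$. Also $e_N=d_N$. Put $e_{-1}=d_{-1}=0$.

\emph{Lower bound for $\ell(Y)$.} Choose a coordinate subspace $S$ complementary to $T$, with $n-e_j+e_{j-1}$ coordinates of level $j$. The scheme $\{g_1=\dots=g_c=0\}$ is Cohen--Macaulay at $y$, so it meets the transversal slice $y+S$ there with length $\ell(Y)$. Replace each coordinate of level $j$ on $S$ by the $p^j$-th power of a new variable. This multiplies the length by the product of the weights, and each $g_l$ then vanishes to order at least $\vartheta$. Hence
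\[
\ell(Y)\ge\vartheta^c\,p^{-\sum_jj(n-e_j+e_{j-1})}.
\]

\emph{Upper bound.} Make a general linear change of the coordinates of level $0$. Choose, level by level, a transcendence basis $t'$ of $\mathbf k(Y)$ with $d_j-d_{j-1}$ coordinates of level $j$. Then $[\mathbf k(Y):\mathbf k(t')]\ge\deg Y_0$. Regard the $g_l$ as polynomials over $\mathbf k(t')$ in the other $c$ coordinates. The same substitution of powers and B\'ezout's inequality give
\[
\sum_Y\ell(Y)\,[\mathbf k(Y):\mathbf k(t')]\le d^c\,p^{-\sum_jj(n-d_j+d_{j-1})},
\]
where the sum is over all $Y$ with the given $i$ and $t'$. Combining the two bounds and summing by parts, we get
\begin{equation}\label{bez}
\sum_Y\deg Y_0\cdot p^{\sum_{j<N}(d_j-e_j)}\le(\rho(s+1))^s.
\end{equation}
Since $p>\delta$, it follows that $e_0=d_0$ for every $Y$.

Suppose that $d_0=n$, so that $\mathfrak g_0\subset T$. Let $\partial_{lj}$ be the invariant vector field equal to $\partial/\partial t_{lj}$ at the origin. The fields $\partial_{l0}$ preserve the ideal of $Y$, and hence so do their iterated $p$-th powers. By homogeneity, $\partial_{lj}^p$ is a multiple of $\partial_{l,j+1}$ for $j<N$. The multiple is $1$, because $\partial_{lj}t_{lj}=1$ and $\partial_{lj}t_{l,j+1}=-t_{lj}^{p-1}$. Therefore $T=\mathfrak g$, which contradicts $Y\ne G$.

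So each $Y_0$ is a proper subvariety of $\mathbb A^n$, and it lies in a hypersurface of degree at most $\deg Y_0$. We conclude by summing \eqref{bez} over the at most $s2^s$ choices of $i$ and $t'$.
\end{proof}

\section{Proof of Theorem \ref{tech}}\label{sec:tech}
We may assume that $n=\dim X\ge1$, that $A$ is very ample, and that $\epsilon\le1$ is rational. We prove \eqref{techineq} with $3\epsilon$ in place of $\epsilon$. Fix the following data over $\CC$.
\begin{itemize}
\item A finite morphism $\pi:X\to\PP^n$ with $\pi^*\OO(1)=A$, and affine coordinates $t_1,\dots,t_n$.
\item An effective divisor on $\PP^n$ containing the hyperplane at infinity, the branch locus and $\pi(D)$, with pull-back $H$. We take its multiplicities so large that each $t_l$ is a section of $\OO(H)$ and each $\partial/\partial t_l$ is a section of $T_X(-\log D)(H)$.
\item A birational morphism $\nu:\tilde X\to X$ from a smooth projective variety, and a filtration of $\nu^*\Omega^1_X(\log D)$ whose quotients are line bundles $L_1,\dots,L_n$.
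\item A very ample $\tilde A$ on $\tilde X$ such that all $\tilde A\pm L_i$ are ample, and an integer $a\ge1$ such that $a\nu^*A-\tilde A$ and $aA+K_X+D$ have nonzero sections.
\end{itemize}
A \emph{good reduction} is a model of these data over the Witt ring of some $\overline{\mathbb F}_p$ for which the listed properties persist, also on the special fiber. The constants $c_1,c_2,\dots$ below are positive and depend only on the complex data and on $\epsilon$. In particular, they are independent of $p$ and $M$.

\subsection{The auxiliary section}
Put $h_N=\sum_{j\le N}1/j$ and $\kappa=h_N/(nN+1)$. For sufficiently divisible $M$ put
\[
m=\kappa M,\qquad\LL=m(\epsilon A-K_X-D).
\]

\begin{lemma}\label{section}
There is an $N$, depending only on the complex data and $\epsilon$, such that for every good reduction $H^0(\bar X,\mathcal E_M\otimes\LL)\ne0$ for all large and divisible $M$.
\end{lemma}
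\begin{proof}
Put $\eta=\epsilon/a$. Sections descend along $\nu$, so it suffices to find a nonzero section of $\nu^*\mathcal E_M\otimes(\eta m\tilde A-m\sum L_i)$ on the special fiber of $\tilde X$. By \eqref{graded}, this bundle has a filtration with line bundle quotients
\[
\Gamma=\sum_i(\rho_i-m)L_i+\eta m\tilde A,\qquad\rho_i=\sum_jp^jm_{ij},
\]
indexed by the integers $m_{ij}\ge0$ with $\sum jp^jm_{ij}\le M$. Since $h^0-h^1$ is superadditive in exact sequences, it is enough to show that the average of $h^0(\Gamma)-h^1(\Gamma)$ is positive.

Put $e=\sum_i|\rho_i/m-1|$. Both $\Gamma+(e-\eta)m\tilde A$ and $(e+\eta)m\tilde A-\Gamma$ are nef. If $e\le\eta/2$ and $M$ is large, Fujita's vanishing theorem \cite{Fuj} and Riemann--Roch give $h^1(\Gamma)=0$ and $h^0(\Gamma)\ge c_1m^n$.

For arbitrary $e$, put $q=\lceil(1+e)m\rceil$. Fujita's theorem gives $h^1(\Gamma+q\tilde A)=0$. For a smooth $S\in|\tilde A|$ we deduce
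\[
h^1(\Gamma)\le\sum_{l=1}^qh^0\big(S,(\Gamma+l\tilde A)|_S\big)\le c_2(1+e)^nm^n.
\]
The last bound is clear for $n=1$. For $n\ge2$ it holds because the order of a nonzero section at a point of $S$ is at most the degree of its divisor.

As $M\to\infty$, the numbers $y_{ij}=jp^jm_{ij}/M$ become uniformly distributed on the simplex $\{y\ge0,\ \sum y_{ij}\le1\}$. This limit distribution is independent of $p$. For it, the variables $(nN+1)y_{ij}$ have mean $1$, $k$-th moment at most $k!$, and negative covariances. Hence
\[
\rho_i/m=h_N^{-1}\sum_jj^{-1}(nN+1)y_{ij}
\]
has mean $1$, variance at most $2/h_N^2$, and $2n$-th moment at most $(2n)!$. By the Chebyshev and Cauchy--Schwarz inequalities, the integral of $(1+e)^n$ over $\{e\ge\eta/2\}$ tends to $0$ as $N\to\infty$. This proves the lemma.
\end{proof}

We fix this $N$. Given a good reduction, we fix $M$ and a nonzero section $\Phi$ of $\mathcal E_M\otimes\LL$.

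\subsection{A key technical result}
Let $K$ be a field containing $\mathbf k$, and let $Q\in(X\setminus H)(W(K))$. Let $I_e\subset W(K[[\tau]])$ be the ideal of vectors whose $j$-th component has only monomials of weight at least $ep^j$. Then $I_eI_{e'}\subset I_{e+e'}$, and the ring is complete for this filtration. The map $t$ is \'etale on $X\setminus H$. So there is a unique point $Q_\tau\equiv Q\pmod{I_1}$ with $t(Q_\tau)=t(Q)+\tau$.

The series $\Phi(Q_\tau)\in K[[\tau]]$ is nonzero, being the expansion of $\Phi$ in local coordinates. Let $\Lambda$ be its homogeneous part of least weight $\sigma$. We call $\sigma$ the \emph{index} of $\Phi$ at $Q$. The coefficients of $\Lambda$ are well defined elements of the fiber of $\LL$ at the reduction of $Q$.

\begin{proposition}\label{index}
Let $\phi:C\to\bar X$ have image not contained in $\bar H$, and let $Q$ be a $\Theta$-bounded lift of $\phi$. Then
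\[
\deg\phi^*\LL+M\deg\Theta+(N+1)\,\sigma\,(\deg\Theta+\deg\phi^*H)\ge0.
\]
\end{proposition}
\begin{proof}
Fix $v\in C$. Choose a chart around $\phi(v)$ on which $\LL$ is trivial and $H=\{b=0\}$. Let $\tau'$ be a new set of variables, and let $Q'$ be the deformation of $Q$ with $x_i(Q')=x_i(Q)(1+\tau_i')$.

The reduction of $Q'$ is a point over $\OO_v[[\tau']]$, so the coefficients of the polynomial $\Phi$ take integral values there. Moreover
\[
(1,\xi_{i1}(Q'),\dots)=(1,\xi_{i1}(Q),\dots)\cdot(1+\tau'_i)/[1+\tau'_{i0}].
\]
Both factors lie in $W^{\theta_v}(\OO_v[[\tau']]\otimes K)$, where the degree function is the pole order at $v$. Since $\deg\Phi\le M$, all coefficients of the series $\Phi(Q')$ have order at least $-M\theta_v$. Let $\Lambda'$ be its part of least weight.

By Taylor's formula, $Q_\tau$ is obtained from $Q'$ by a substitution
\[
\tau'\equiv J\tau\pmod{I_2},\qquad J=\big(x_i^{-1}\partial x_i/\partial t_l\big)(Q)\in\mathrm{GL}_n(W(K)).
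\]
The map $\tau\mapsto J\tau$ is an automorphism that preserves weights. Hence $\Lambda(\tau)=\Lambda'(J\tau)$.

The entries of $J$ are values of functions $h/b$ with $h$ regular. By Lemma \ref{jets}(iii), their $j$-th components have order at least $-p^j\lambda_v$, where
\[
\lambda_v=(N+1)\big(\theta_v+v(\phi^*\bar b)\big).
\]
By homogeneity, the coefficients of the $j$-th components of $J\tau$ obey the same bound. Thus every coefficient of $\Lambda$ has order at least $-M\theta_v-\sigma\lambda_v$. A nonzero coefficient of $\Lambda$ is a rational section of $\phi^*\LL$, and summing its orders over $v$ gives the result.
\end{proof}

\begin{lemma}\label{norm}
There is a nonzero $\Psi\in\mathbf k[G]$ of weight at most $c_3M$ such that, for every $Q$ as above, the index of $\Psi$ at $t(Q)$ is at least the index of $\Phi$ at $Q$.
\end{lemma}
\begin{proof}
In a chart where $H=\{b=0\}$, Lemma \ref{jets}(iii) expresses $t_{lj}=\iota(t_l)_j$ in the $\xi$'s by a triangular system. The inverse of the diagonal block of level $j$ has denominator $\bar b^{p^j}$. We solve the system by induction on $j$. This writes $\xi_{ij}$ as a polynomial in the $t_{lj'}$ with $1\le j'\le j$, with denominator $\bar b^{3j^2p^j}$. Its degree is at most $jp^j$ when $t_{lj'}$ is given degree $j'p^{j'}$.

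So $\Phi$ is a polynomial in the $t_{lj}$ with $j\ge1$, of weight at most $M$, with coefficients in $H^0(\bar X,\LL+3NMH)$. After multiplying by a nonzero section, we may assume that the coefficients lie in $H^0(\bar X,c_4MA)$. Let $\Psi$ be the norm of this polynomial along $\pi$, written in the affine coordinates $t_{l0}$. It has weight at most $(c_4+1)M\deg\pi$. Over $\bar X\setminus\bar H$, its pull-back is the product of $\Phi$ and a regular section. This gives the claim on indices.
\end{proof}

\subsection{Proof of Theorem \ref{tech}}
Put $c=1/\kappa$. Consider $(g,\gamma)$ with $\gamma(C)\not\subset\Delta\cup g^{-1}(H)$, and write
\[
\phi=g\gamma,\qquad h=\deg\phi^*A,\qquad\mu=\mu^+_{\max}(\gamma^*\Omega^1_V(\log\Delta)).
\]
Call $(g,\gamma)$ \emph{bad} if $\deg\phi^*(K_X+D)>c\mu+3\epsilon h$. In that case $h>0$.

All these quantities are multiplied by the degree under a finite cover of $C$. So for a bad pair we may assume that there is an effective divisor $\Theta$ with
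\[
\mu<\deg\Theta\le\mu+\epsilon\kappa h.
\]
The bundle $\gamma^*T_V(-\log\Delta)(\Theta)$ has positive minimal slope, and is therefore ample. Since $\deg\phi^*(K_X+D)=O(h)$, badness gives
\begin{equation}\label{numbers}
\deg\Theta\le c_5h,\qquad\deg\phi^*\LL+M\deg\Theta\le-\epsilon\kappa Mh.
\end{equation}

Suppose that we have a good reduction to which $(V,\Delta)$, $g$, $\gamma$ and $\Theta$ extend with all the properties above. Apply Lemma \ref{lift} to $(V,\Delta)$, and compose the lift with $g$. After an inseparable cover, which preserves \eqref{numbers}, we obtain a $\Theta$-bounded lift $Q$ of the reduction of $\phi$. Proposition \ref{index} and \eqref{numbers} show that $\Phi$ has index at least $c_6M$ at $Q$. By Lemma \ref{norm}, so does $\Psi$ at $t(Q)$.

Let $\delta$ be the constant of Lemma \ref{zero} for $\rho=\max(1,c_3/c_6)$. If $p>\delta$, the reduction of $\pi\phi(C)$ lies in a hypersurface of degree at most $\delta$. This hypersurface depends only on $\Psi$, and not on the bad pair.

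We claim that over $\CC$ the curves $\pi\phi(C)$ of all bad pairs lie in one hypersurface of degree at most $\delta$. Otherwise, by linear algebra, finitely many of them already lie in no such hypersurface. Spread out these finitely many pairs and the fixed data over a finitely generated subring of $\CC$ that is smooth over $\mathbb Z$. After localizing, we may assume that all primes up to $\delta$ are invertible and that all the properties above hold in every fiber, including the absence of a common hypersurface. By smoothness, an $\overline{\mathbb F}_p$-point of this ring lifts to the Witt ring. The resulting good reduction contradicts the previous paragraph.

Let $Z$ be the union of $H$ and the preimage of this hypersurface. The constants used are explicit functions of $\epsilon$, $a$ and intersection numbers of the fixed data. \qed

\medskip
Combining Theorem \ref{tech} with Lemma \ref{approx} gives the form that we shall use.

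\begin{corollary}\label{movable}
Let $Z$ be as in Theorem \ref{tech}. Let $g:(V,\Delta)\to(X,D)$ be a morphism of log pairs with $\dim V\ge2$ and $g(V)\not\subset Z$. If $\beta$ is a movable class on $V$ with $\mu_{\min,\beta}(T_V(-\log\Delta))\ge0$, then $g^*(K_X+D-\epsilon A)\cdot\beta\le0$.
\end{corollary}

\section{Proof of Theorem \ref{main}}\label{sec:main}
The following lemma is where Conjecture \ref{conj}(a) will be applied.

\begin{lemma}\label{quot}
Let $(V,\Delta)$ be a log pair, and let $\psi:V\dashrightarrow B_0$ be a dominant rational map to a projective variety of dimension $b\ge1$. Let $\LL_\psi\subset\Omega^b_V(\log\Delta)$ be the saturated invertible subsheaf generically spanned by the pull-back of a $b$-form on $B_0$. There are a log pair $(B,D_B)$, with $B$ birational to $B_0$, and a proper closed subset $S\subset V$ such that
\[
T_{\LL_\psi,F}(r)\le T_{K_B+D_B,\psi F}(r)-N^{(1)}_{\psi F}(D_B,r)+O(1)
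\]
for every entire curve $F:\CC\to V\setminus\Delta$ not contained in $S$.
\end{lemma}
\begin{proof}
By weak toroidalization \cite[Theorem 1.1]{ADK}, there is a birational morphism $\nu:\tilde V\to V$ on which $\psi$ becomes a toroidal morphism of log pairs $(\tilde V,\tilde\Delta)\to(B,D_B)$, with $\nu^{-1}(\Delta)\subset\tilde\Delta$. Then $\psi^*\Omega^1_B(\log D_B)$ is a subbundle of $\Omega^1_{\tilde V}(\log\tilde\Delta)$. So $\nu^*\LL_\psi$ maps into $\psi^*(K_B+D_B)$, and
\[
\psi^*(K_B+D_B)=\nu^*\LL_\psi+R
\]
with $R$ effective. Choose $S$ so that $F$ lifts to a curve $\tilde F$ not contained in $R\cup\tilde\Delta$. By the first main theorem, it suffices to show that $\tilde F(z_0)\in R$ whenever $\psi\tilde F(z_0)\in D_B$.

Near such a point write $\nu^*\omega=h\,\psi^*\omega_B$. Here $\omega$ and $\omega_B$ are local generators of $\LL_\psi$ and $K_B+D_B$, and $h$ is an equation of $R$. The vector field $(z-z_0)\partial_z$ defines a holomorphic section of $\tilde F^*T_{\tilde V}(-\log\tilde\Delta)$. Let $\zeta$ be its value at $z_0$.

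The image of $\zeta$ in $T_V$ is zero, and $\omega$ is a holomorphic form because $F(z_0)\notin\Delta$. So the contraction of $\nu^*\omega$ with $\zeta$ vanishes. The image of $\zeta$ in $T_B(-\log D_B)$ is nonzero, since its residues are the orders of contact with the components of $D_B$. By the subbundle property, the contraction of $\psi^*\omega_B$ with $\zeta$ is nonzero. Hence $h(\tilde F(z_0))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove \eqref{abc} with $3\epsilon$ in place of $\epsilon$. Choose $c_0>0$ with $c_0A-D$ ample, and an integer $q\ge c_0/\epsilon$.

\smallskip
\textbf{Step 1: the exceptional set.} Let $w$ be the coordinate on $\PP^1$, and let $\mathbb G_m$ act by scaling $w$. On $X\times\PP^1$, consider the ideal cosupported on $D\times\{0\}$ and locally generated there by $w^q$ and an equation $s$ of $D$. Take an equivariant log resolution $\rho:X'\to X\times\PP^1$ of this ideal and of the divisor $(D\times\PP^1)\cup\{w=0,\infty\}$, with centers over $D\times\{0\}$. Let $D_1$ be the strict transform of $D\times\PP^1$, and put $D'=D_1+\{w=\infty\}$.

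Let $E_0$ be the reduced preimage of $\{w=0\}$. Logarithmic forms pull back to logarithmic forms, so $K_{X'}+D'+E_0-\rho^*(K_X+D)$ is represented by an effective exceptional divisor. Since $E_0\le\rho^*\{w=0\}$, we have
\begin{equation}\label{canon}
K_{X'}+D'\sim\rho^*\big(K_X+D-\OO_{\PP^1}(1)\big)+E,
\end{equation}
with $E$ effective and supported on $E_0$.

Choose an ample $A'$ on $X'$ equal to $c'\rho^*(A+\OO_{\PP^1}(1))$ minus an effective exceptional divisor. Let $Z'$ be the set given by Theorem \ref{tech} for $(X',D')$, $A'$ and $\epsilon'=\epsilon/(c'(1+c_0))$. Put
\[
Z=D\cup\{x\in X\setminus D:\{x\}\times\PP^1\subset Z'\}.
\]
This is a proper closed subset of $X$. From now on $f$ is as in the theorem, and $T(r)=T_{A,f}(r)$.

\smallskip
\textbf{Step 2: an auxiliary function.} Write $f^*D=\sum m_i[a_i]$ and put $k_i=\lceil m_i/q\rceil$. Choose points $b_i\notin f^{-1}(D)$ with $\sum k_i|a_i-b_i|^{1/2}<\infty$. The product
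\[
w(z)=\prod_i\Big(\frac{z-a_i}{z-b_i}\Big)^{k_i}
\]
converges to a meromorphic function. We have $\log^+|1/w|\le\sum k_i|a_i-b_i|^{1/2}|z-a_i|^{-1/2}$. The mean of $|z-a|^{-1/2}$ on $|z|=r$ is bounded uniformly in $a$ and $r\ge1$. So $m_w(0,r)=O(1)$, and therefore
\begin{equation}\label{Tw}
T_w(r)\le N^{(1)}_f(D,r)+\epsilon T(r)+O(1),\qquad T_w(r)\le c_0T(r)+O(1).
\end{equation}

The lift of $(f,w)$ to $X'$ does not meet $D_1$. Indeed, it could do so only at some $a_i$, where $w=0$. Near a point of $D_1$ over $w=0$, the invertible ideal $(s,w^q)$ is generated by $w^q$, because $s$ vanishes identically on $D_1$ and $w$ does not. So $s/w^q$ is regular there and vanishes on $D_1$. This would force $m_i>qk_i$, which is false.

\smallskip
\textbf{Step 3: the source.} Let $V_0\to X$ be a resolution of the Zariski closure of $f$ on which the reduced preimage $\Delta_0$ of $D$ has simple normal crossings. Resolve the map $V_0\times\PP^1\dashrightarrow X'$ equivariantly, with centers over $\Delta_0\times\{0\}$. We obtain $g:V\to X'$ such that the preimage of $(\Delta_0\times\PP^1)\cup\{w=0,\infty\}$ has simple normal crossings. Put
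\[
\Delta_1=g^{-1}(D_1)_{\rm red},\qquad\Delta_\infty=\{w=\infty\},\qquad\Delta=\Delta_1+\Delta_\infty.
\]
Then $g:(V,\Delta)\to(X',D')$ is a morphism of log pairs. Since $f$ is not contained in $Z$, we have $g(V)\not\subset Z'$.

By Step 2, $(f,w)$ lifts to $F:\CC\to V\setminus\Delta_1$, and all characteristic functions of $F$ are $O(T(r))$. The curve $F$ need not be Zariski dense, but the union of its $\mathbb G_m$-translates is. So a general translate is not contained in any given proper closed subset.

Let $\psi:V\dashrightarrow B_0$ be dominant, with $\dim B_0\ge1$, and suppose that it factors through $V_0$. Then $\psi$ and $\LL_\psi\subset\Omega^b_V(\log\Delta_1)$ are invariant, and $\psi F$ gives a quotient of $f$. Lemma \ref{quot}, applied to a general translate of $F$, and our hypothesis give
\begin{equation}\label{Lpsi}
T_{\LL_\psi,F}(r)\exc o(T(r)).
\end{equation}
The sheaves $\LL_\psi$ fall into countably many numerical classes. Choose one $\psi$ for each class. Taking a union of sufficiently remote tails of the exceptional sets of radii, we find a single set $\mathcal X$ of finite measure outside which \eqref{Lpsi} holds for all the chosen $\psi$.

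Let $r_k\to\infty$ be any sequence outside $\mathcal X$. After passing to a subsequence, the formula
\[
M\cdot\alpha=\lim_{k\to\infty}T_{M,F}(r_k)/T(r_k)
\]
defines a class $\alpha\in N_1(V)_{\mathbb R}$. It is movable, because every effective divisor has a translate that does not contain $F$. By \eqref{Lpsi},
\begin{equation}\label{Lalpha}
\LL_\psi\cdot\alpha\le0\quad\text{for every $\psi$ that factors through $V_0$.}
\end{equation}

\smallskip
\textbf{Step 4: slopes.} Let $\varphi$ be the class of a general fiber of $V\to V_0$. Fix $\eta>0$, and take slopes with respect to the movable class $\beta=\alpha+\eta\varphi$. Put $\TT=T_V(-\log\Delta_1)$, and let $\mathcal G\subset\TT$ be the saturated invertible subsheaf tangent to the fibers. The generator $w\partial_w$ of the action is a nonzero section of $\mathcal G(-\Delta_\infty)$. Hence
\[
\mathcal G\cdot\beta\ge\Delta_\infty\cdot\beta\ge\eta.
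\]

We claim that $\mu_{\min}(\TT)\ge0$. Let $\mathcal P$ be the largest term of the Harder--Narasimhan filtration of $\TT$ whose slopes are all positive. It contains $\mathcal G$, and we may assume that $\mathcal P\ne\TT$. By (M1), the map $\bigwedge^2\mathcal P\to\TT/\mathcal P$ induced by the Lie bracket vanishes. So the saturation of $\mathcal P$ in $T_V$ is a foliation, again of positive minimal slope. By (M2) it is defined by a dominant rational map $\psi$. This map factors through $V_0$ because $\mathcal G\subset\mathcal P$.

We have $\det(\TT/\mathcal P)=\LL_\psi^\vee$, and $\LL_\psi$ is trivial on a general fiber of $V\to V_0$. By \eqref{Lalpha}, the degree of $\TT/\mathcal P$ is nonnegative. All its Harder--Narasimhan slopes are at most $0$, so they all vanish. This proves the claim.

Near $\Delta_\infty$ the variety $V$ is a product. So there is an exact sequence
\[
0\to\mathcal G(-\Delta_\infty)\to T_V(-\log\Delta)\to\TT/\mathcal G\to0.
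\]
It follows that $\mu_{\min}(T_V(-\log\Delta))\ge0$.

\smallskip
\textbf{Step 5: conclusion.} Apply Corollary \ref{movable} and let $\eta\to0$. Using \eqref{canon} and \eqref{Tw}, we get
\[
\lim_{k\to\infty}\frac{T_{K_X+D,f}(r_k)-T_w(r_k)}{T(r_k)}\le g^*(K_{X'}+D')\cdot\alpha\le\epsilon'g^*A'\cdot\alpha\le\epsilon.
\]
Every sequence tending to infinity outside $\mathcal X$ has a subsequence with this property. Together with the first inequality in \eqref{Tw}, this gives
\[
T_{K_X+D,f}(r)\le N^{(1)}_f(D,r)+3\epsilon T(r)
\]
for all large $r\notin\mathcal X$.
\end{proof}

\section{Unconditional cases of the conjecture}\label{sec:appl}
\subsection{Proof of Theorem \ref{uncond}}
By Theorem \ref{main}, it suffices to verify Conjecture \ref{conj}(a) for every quotient of $f$ and every log pair $(B,D_B)$ on its target.

In case (i) we have $\dim B\le2$. For $\dim B=1$ the statement is the classical second main theorem, or the Riemann--Hurwitz formula if the quotient is a rational function. For $\dim B=2$ it is exactly \cite[Theorem 1.1]{GHX2}.

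In case (ii), the Zariski closure of $(u_1,\dots,u_k)$ is a translate of a subtorus, by Borel's theorem. So every quotient has the form $\psi\circ u$. Here $u$ is a Zariski dense entire curve in a torus $\mathbb T$, and
\[
\psi=[P_0:\dots:P_l]:\mathbb T\dashrightarrow B\subset\PP^l
\]
is dominant and given by nonzero Laurent polynomials without common factor. After passing to a quotient torus, we may assume that the exponents occurring in the $P_i$ affinely span the character space.

We use the main theorem of \cite{NWY} in the following form. For a reduced divisor $D_0\subset\mathbb T$ there is a smooth projective toric compactification $\overline{\mathbb T}$ such that
\begin{equation}\label{nwy}
m_u(\overline D_0,r)+N_u(D_0,r)-N^{(1)}_u(D_0,r)\exc o(T_u(r)).
\end{equation}
Moreover, $N_u(Y,r)\exc o(T_u(r))$ for every closed subscheme $Y\subset\mathbb T$ of codimension at least two.

Let $D_1$ be the union of the prime divisors of $\mathbb T$ that $\psi$ maps into $D_B$. Let $D_2$ be the zero set of a general linear combination of the $P_i$. Take $D_0$ containing $D_1$, $D_2$ and the zeros of all $P_i$. By \eqref{nwy},
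\begin{equation}\label{Di}
T_{\overline D_i,u}(r)\exc N^{(1)}_u(D_i,r)+o(T_u(r)),\qquad i=1,2.
\end{equation}

Away from $\overline D_0$, the base ideal of $\psi$ is monomial. We principalize it there by a smooth toric modification $\overline{\mathbb T}'$. Then we choose a resolution $\nu:V\to\overline{\mathbb T}'$, with centers over $\overline D_0$, with two properties: $\psi$ is a morphism on $V$, and the union $\Delta$ of $\psi^{-1}(D_B)$ and the preimage of the toric boundary has simple normal crossings.

Let $E$ be the exceptional divisor of $\nu$. It lies over $\overline D_0$, and $Y=\nu(E)\cap\mathbb T$ has codimension at least two. Hence $T_{E,u}(r)\exc o(T_u(r))$.

The divisor $\overline D_2$ is big, because its Newton polytope has full dimension. Outside $Y$, the map $\psi$ sends $D_2$ into a hyperplane. So \eqref{Di} with $i=2$ shows that $T_u(r)\exc O(T_{\psi u}(r))$.

Wedging with suitable invariant forms of $\mathbb T$ gives a nonzero map $\psi^*(K_B+D_B)\to K_V+\Delta$. Also, $K_V+\Delta$ is bounded above by the pull-back of $\overline D_1$ plus a multiple of $E$. Outside $Y$, the map $\psi$ sends $D_1$ into $D_B$. So \eqref{Di} with $i=1$ gives
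\[
T_{K_B+D_B,\psi u}(r)\exc N^{(1)}_{\psi u}(D_B,r)+o(T_{\psi u}(r)).\qed
\]

\subsection{Proof of Corollary \ref{cor}}
For (1), apply Theorem \ref{uncond} to $D=\sum H_i$. For (2), write $K_X+D\sim_{\mathbb Q}3\epsilon A+E$ with $\epsilon>0$ and $E$ effective, and add the support of $E$ to $Z$. Then \eqref{abc} gives $\epsilon T_{A,f}(r)\exc N^{(1)}_f(D,r)$. \qed

\section{Remarks on the Zariski dense case}\label{sec:remarks}
We have not proved Conjecture \ref{conj}(a) in dimension three or more. By Theorem \ref{main}, it is all that remains of Conjecture \ref{conj}.

The obstacle for our method is Lemma \ref{lift}. It needs an algebraic source that can be reduced modulo $p$ and whose logarithmic tangent bundle is almost nonnegative. An entire curve has no such reduction. We used its Zariski closure instead, and the nonnegativity on that closure came from part (a). For a Zariski dense curve this argument is circular.

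\end{document}
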